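\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\def\N{\mathbb N}\def\C{\mathbb C}\def\R{\mathbb R}
\def\T{\mathbb T}\def\Z{\mathbb Z}\def\PP{\mathbb P}
\def\Im{\operatorname{Im}}

\begin{document}
\title{\textbf{The critical regularity in KAM theory\\ with infinitely many degrees of freedom}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how smooth a potential must be for Kolmogorov's theorem to hold for infinitely many coupled rotators. The growth of derivatives is measured by a sequence $M$, and the dependence on the $j$-th angle by a weight $a_j$. We prove that almost every torus persists, for every width of regularity, if and only if $(M_{2n}a_1^2\cdots a_n^2)^{1/n}$ tends to zero.

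Beyond the threshold, any given frequency can be destroyed by an arbitrarily small trigonometric polynomial. If $M$ has moderate growth, all the tori of a fixed region can be destroyed at once. For $a_j=j^{-\alpha}$ the critical class is the Gevrey class of exponent $\alpha$.

The method also gives the critical Fourier decay $\exp(-(\ln y)^{d+1})$ for rotators on $\Z^d$ coupled through an exponentially localized coordinate. With $N$ degrees of freedom, it shows that the admissible size of the perturbation is $1/M_{2N}$, up to a factor exponential in $N$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Regularity and dimension in perturbation theory}

With $n$ degrees of freedom, Kolmogorov's theorem \cite{Kol} needs about $2n$ derivatives. Almost every torus survives perturbations that are small in $C^r$ with $r>2n$ (see \cite{Mos,Sal}, and \cite{Pau} for the endpoint). Cheng and Wang \cite{CW} showed that any given frequency can be destroyed when $r<2n$. Herman showed that all tori can be destroyed when $r<n+1$ (see \cite{Wan}).

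Bounemoura and F\'ejoz \cite{BF} developed the theory in the ultra-differentiable classes, where the derivatives of order $l$ are bounded by $s^{-l}M_l$. They sought the threshold between persistence and destruction in terms of $M$. They bounded it on one side by a condition of Bruno--R\"ussmann type, and on the other by a construction of Bessi \cite{Bes}. In finite dimension, however, this threshold only concerns a null set of frequencies, since Diophantine tori persist in every class.

\bigskip

With infinitely many degrees of freedom no finite number of derivatives suffices, and the regularity needed for a \emph{typical} torus becomes the main question. Full-dimensional tori have been constructed for analytic Hamiltonians in \cite{FSW,Pos,CP} and, more recently, in \cite{CGP,TL25,DFP,CDZZ}.

The closest work on regularity is by Tong and Li \cite{TL23}. They linearize vector fields on $\T^\infty$, up to a modifying term, under Gevrey or suitable $C^\infty$ assumptions. Their conditions are sufficient ones, and their discussion of sharpness rests on finite-dimensional counterexamples. We know of no earlier necessary and sufficient condition on the regularity in infinite dimension.

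\bigskip

This article gives such a condition for systems of rotators. The answer lies in the scale of \cite{BF}, and each class considered there is exactly critical for a suitable choice of weights.

The proof of persistence combines Kolmogorov's quadratic step with Moser's analytic smoothing \cite{Mos,Sal}, which was used for Gevrey functions in \cite{Pop,Bou}. The main point is a version of the step whose constants do not depend on the dimension, and which loses only the square of the number of relevant Fourier modes. The converse for one frequency starts from a near resonance, as in \cite{Bes,CW}. We use two resonances and an elementary argument on the eikonal equation. The converse for all frequencies adapts Herman's idea of prescribing the Laplacian of the potential.

\subsection{Ultra-differentiable functions of infinitely many angles}

Let $\T=\R/2\pi\Z$, and let $\Lambda$ be $\{1,\dots,N\}$, $N\ge2$, or $\{1,2,\dots\}$. We give $\T^\Lambda$ the product topology and study the system
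\begin{equation}\label{Ham}\tag{$*$}
\dot\theta_j=p_j,\qquad \dot p_j=-\partial_jf(\theta),\qquad j\in\Lambda,
\end{equation}
whose formal Hamiltonian is $\frac12\sum p_j^2+f(\theta)$. Frequencies are taken in $[0,1]^\Lambda$, with the product Lebesgue measure $\PP$.

Fix weights $1=a_1\ge a_2\ge\dots>0$, tending to zero if $\Lambda$ is infinite. Fix also a positive sequence $M=(M_l)_{l\in\N}$ with $M_0=M_1=1$. For a width $s>0$, let $\mathcal U_s$ be the space of functions on $\T^\Lambda$ which are continuous together with all their partial derivatives, and for which
\[
|f|_s:=\sup_\beta\sup_\theta\frac{s^{|\beta|}|\partial^\beta f(\theta)|}{M_{|\beta|}\,a^\beta}<\infty,\qquad a^\beta=\prod_ja_j^{\beta_j}.
\]
Here $\beta$ ranges over finitely supported multi-indices. Up to a change of width, this is the norm of \cite{BF} on the flat torus whose $j$-th circle has radius $a_j$. For $M_l=l!$ it describes analyticity in the tube $\sum a_j|\Im\theta_j|<s$.

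Two functions measure regularity and dimension respectively:
\[
\Omega(y):=\sup_{l\in\N}\ln\frac{y^l}{M_l},\qquad
W(y):=\prod_j\max(1,a_jy)=\max_{n\ge0}\,a_1\cdots a_ny^n .
\]
Fourier modes at scale $y$, those with $|k_j|\le a_jy$, have amplitude about $e^{-\Omega(sy)}$. There are about $W(y)$ of them.

Put $\mu_l=M_{l+1}/M_l$. Some statements use the following conditions:
\begin{align}
&\text{the sequence $M_l/l!$ is log-convex;}\tag{H1}\label{H1}\\
&\text{there is $B\ge1$ with $\mu_l\le B^l$ for all $l$;}\tag{H2$'$}\label{H2}\\
&\textstyle\sup_{l,j\geq1}\big(M_{l+j}/(M_lM_j)\big)^{1/(l+j)}<\infty.\tag{MG}\label{MG}
\end{align}
Conditions \eqref{H1} and \eqref{MG} (moderate growth) are those of \cite{BF}. Condition \eqref{H2} is weaker than their (H2).

\subsection{Invariant tori}

An \emph{invariant torus} of \eqref{Ham} is a graph $p=c+\nabla S(\theta)$ with the following properties:
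\begin{itemize}
\item $c\in\ell^\infty$, $S:\T^\Lambda\to\R$ is continuous, and $\nabla S:\T^\Lambda\to\ell^1$ is continuous;
\item the Hamilton--Jacobi equation holds for some constant $E$:
\begin{equation}\label{HJ}
c\cdot\nabla S+\tfrac12|\nabla S|^2+f=E;
\end{equation}
\item through each point of the graph passes a complete solution of \eqref{Ham} contained in the graph.
\end{itemize}
For finite $\Lambda$, this is a continuous invariant Lagrangian graph in an energy level.

The torus \emph{has frequency} $\omega$ if these solutions can be chosen so that $\theta_j(t)/t\to\omega_j$ for all $j$. It is a \emph{KAM torus} if they are of the form $\theta(t)=\psi(\varphi+t\omega)$, for a homeomorphism $\psi=\mathrm{Id}+u$ of $\T^\Lambda$. Our positive results produce KAM tori, while the negative ones exclude arbitrary invariant tori.

In a given normed space of potentials, we say that:
\begin{itemize}
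\item \emph{the KAM theorem holds} if for every $\gamma>0$ there are $\varepsilon>0$ and a set $\mathcal K$ with $\PP(\mathcal K)\ge1-\gamma$, such that every $f$ of norm at most $\varepsilon$ has a KAM torus of each frequency $\omega\in\mathcal K$;
\item \emph{$\omega$ can be destroyed} if there are arbitrarily small $f$ with no invariant torus of frequency $\omega$;
\item \emph{all tori can be destroyed} if there are arbitrarily small $f$ with no invariant torus in the region $\{\sup_j|p_j|\le2\}$.
\end{itemize}

\subsection{KAM type results and their converses}

Here is our main result.

\begin{Main}\label{main}
Let $\Lambda$ be infinite, let $M$ satisfy \eqref{H1} and \eqref{H2}, and put
\[
s_*:=\limsup_{n\to\infty}\Big(M_{2n}^{1/2}\,a_1\cdots a_n\Big)^{1/n}\in[0,+\infty].
\]
There is $A\ge1$, depending only on $M$, such that:
\begin{enumerate}
\item[(i)] if $s>As_*$, the KAM theorem holds in $\mathcal U_s$;
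\item[(ii)] if $s<s_*/A$, every $\omega\in[0,1]^\Lambda$ can be destroyed in $\mathcal U_s$;
\item[(iii)] if $s<s_*/A$ and $M$ satisfies \eqref{MG}, all tori can be destroyed in $\mathcal U_s$.
\end{enumerate}
In particular, the KAM theorem holds for every width if and only if $s_*=0$, and for some width if and only if $s_*<\infty$.
\end{Main}

\begin{example}
Let $M_l=l!^\alpha$ with $\alpha\ge1$, and let $a_j=j^{-\alpha_0}$. Then $s_*$ equals $0$, $2^\alpha$ or $+\infty$ according as $\alpha<\alpha_0$, $\alpha=\alpha_0$ or $\alpha>\alpha_0$. Below the critical Gevrey exponent $\alpha_0$ almost every torus persists. Above it, all tori can be destroyed. At $\alpha=\alpha_0$, the first holds for large widths and the second for small widths.
\end{example}

\begin{example}
Let $a_j=e^{1-j}$ and $M_l=l!\,e^{ql(l-1)}$. The KAM theorem holds for every width if $q<1/4$, and for no width if $q\ge1/4$.
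\end{example}

\begin{example}
Let $M$ satisfy \eqref{H1} and \eqref{H2}, and take $a_j=1/\mu_{2j-2}$. Then $1\le M_{2n}^{1/2}a_1\cdots a_n\le\mu_{2n-1}^{1/2}$, so $1\le s_*\le B$. Thus every class of \cite{BF} is critical for some weights.
\end{example}

Theorem~\ref{main} follows from three quantitative statements. They need no assumption on $M$, and $\Lambda$ may be finite. The letter $C$ denotes absolute constants.

\begin{Main}\label{KAM}
For $0<\gamma<1$ there is a set $\mathcal K$ with $\PP(\mathcal K)\ge1-\gamma$, depending only on $\gamma$ and the weights, with the following property. If $0<\kappa\le1$ and
\[
|f|_s\le\frac{\kappa\gamma^4}{C}\,\inf_{y\ge1}\frac{e^{\Omega(sy/C)}}{y^{13}\,W(Cy)^2},
\]
then \eqref{Ham} has a KAM torus of each frequency $\omega\in\mathcal K$. On this torus $|u|_{\ell^2}\le\kappa$ and $|p-\omega|_{\ell^1}\le\kappa$.
\end{Main}

\begin{Main}\label{one}
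For every $y\ge1/a_2$ and every $\omega\in[0,1]^\Lambda$, there is a trigonometric polynomial $f$ with
\[
|f|_s\le Cy^{14}\,\frac{e^{\Omega(4sy)}}{W(y)^2}
\]
for which \eqref{Ham} has no invariant torus of frequency $\omega$.
\end{Main}

\begin{Main}\label{all}
For every $y$ with $W(y)>16$, there is a trigonometric polynomial $f$ with
\[
|f|_s\le Cy^{2}\,\frac{e^{\Omega(2sy)}}{W(y)}
\]
for which \eqref{Ham} has no invariant torus in $\{\sup_j|p_j|\le2\}$.
\end{Main}

In finite dimension, these bounds show how the smallness condition depends on the number of degrees of freedom.

\begin{corollary}\label{finite}
Let $a_1=\dots=a_N=1$, and let $M$ satisfy \eqref{H1} and \eqref{H2}. Let $\varepsilon_N$ be the supremum of those $\varepsilon$ for which some set of frequencies of measure $1/2$ persists under all $f$ with $|f|_s\le\varepsilon$. Then, for fixed $s$,
\[
\ln(1/\varepsilon_N)=\ln M_{2N}+O(N),\qquad N\to\infty.
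\]
For $M_l=l!^\alpha$, this equals $2\alpha N\ln N+O(N)$.
\end{corollary}

\subsection{Other spatial structures}

The method is not tied to the spaces $\mathcal U_s$. Consider first rotators indexed by a set $\Lambda\subset\Z^d$ containing $0$, and coupled through one localized coordinate:
\begin{equation}\label{coll}
f(\theta)=V(X(\theta)),\qquad X(\theta)=\sum_{j\in\Lambda}e^{-|j|}(1-\cos\theta_j).
\end{equation}
Here $|j|$ is the sup norm. The only datum is a function $V:\R\to\R$, which we measure by $|V|_s=\sup_ls^l\|V^{(l)}\|_\infty/M_l$.

\begin{Main}\label{lattice}
Put $\ell=\liminf_{y\to\infty}\Omega(y)/(\ln y)^{d+1}$. There are constants $0<c_d<C_d$, depending only on $d$, such that the following holds for every $s>0$.
\begin{enumerate}
\item[(i)] If $\ell>C_d$, the KAM theorem holds for the potentials \eqref{coll}, with $\varepsilon$ independent of $\Lambda$.
\item[(ii)] If $\ell<c_d$ and $M$ satisfies \eqref{H1}, there are $V$ with $|V|_s$ arbitrarily small such that \eqref{Ham} has no invariant torus in $\{\sup_j|p_j|\le2\}$ whenever $\Lambda$ contains a large enough cube centered at $0$.
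\end{enumerate}
\end{Main}

So $C^\infty$ smallness of $V$ is not enough, while Gevrey regularity of any order is more than enough. The critical sequences are $M_l=\exp(ql^{1+1/d})$. For $d=2$ this is the growth considered in the last example of \cite[\S1.4]{BF}, where no frequency satisfies the arithmetic condition of that paper.

Next take $\Lambda=\{1,2,\dots\}$, $\eta>0$, $|k|_\eta=\sum j^\eta|k_j|$, and the norm
\[
\|f\|_{\eta,s}=\sum_k|\hat f_k|\exp\big(s|k|_\eta^{1/(1+\eta)}\big).
\]
For vector fields, \cite{TL23} proves a KAM theorem in such a norm with an extra factor $\ln(1+|k|_\eta)$ in the exponent. For \eqref{Ham} the logarithm is not needed, and nothing more can be gained.

\begin{Main}\label{fourier}
For the norm $\|\cdot\|_{\eta,s}$, the KAM theorem holds if $s$ is larger than a constant depending on $\eta$. All tori can be destroyed if $s<\ln2$.
\end{Main}

These results have several limits. The perturbations depend on the angles only. The critical width is located only up to the factor $A$. Without \eqref{MG}, we do not decide whether \emph{some} torus must survive between the thresholds of Theorems~\ref{one} and~\ref{all}. Translation-invariant lattices and Nekhoroshev estimates are not treated.

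\section{Estimates on functions and small divisors}

\subsection{Smoothing}

Fix an even real Schwartz function $\phi$ whose Fourier transform $\hat\phi$ equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. Let $J_y$ be the convolution with $y\phi(y\,\cdot)$. On $2\pi$-periodic functions, $J_y$ takes the mean value when $y\le1$. The following inequalities of Jackson and Bernstein type are classical.

\begin{lemma}\label{smooth}
If $g:\R\to\R$ is bounded together with its derivatives, then $J_yg$ is entire of exponential type at most $y$, and for all $l\in\N$
\[
\|J_yg\|_\infty\le C\|g\|_\infty,\qquad \|g-J_yg\|_\infty\le C^{l+1}y^{-l}\|g^{(l)}\|_\infty .
\]
A function $G$ of exponential type at most $y$, bounded on $\R$, satisfies $|G(z)|\le\|G\|_\infty e^{y|\Im z|}$ and $\|G'\|_\infty\le y\|G\|_\infty$.
\end{lemma}

\begin{proof}
Choose $m\in L^1(\R)$ with $\hat m(\xi)=1/(i\xi)$ for $|\xi|\ge\frac12$. Then $1-\hat\phi=(1-\hat\phi)\,\hat m^l\,(i\xi)^l$, which gives the second inequality after scaling. The first is clear, and the last sentence is Bernstein's theorem.
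\end{proof}

\subsection{Holomorphic functions on strips}

We now work with a finite number $n$ of angles. Vectors carry the Euclidean norm and matrices the operator norm, while $x\cdot x'=\sum x_jx_j'$ is bilinear. For $\rho\in(0,\infty)^n$, put $\T_\rho=\{|\Im\theta_j|<\rho_j \text{ for all }j\}$, and let $|g|_\rho$ be the supremum of $|g|$ on $\T_\rho$. Inequalities between vectors are meant componentwise, and a scalar added to a vector is added to each component.

Write $\langle g\rangle$ for the mean, $\partial_\omega=\omega\cdot\nabla$, and $h\cdot|k|=\sum h_j|k_j|$. For $h\in(0,\infty)^n$, define
\[
\mathcal D(\omega,h)=\sum_{k\ne0}\frac{e^{-h\cdot|k|}}{|k\cdot\omega|},\qquad
Z(h)=\sum_{k\in\Z^n}e^{-h\cdot|k|}=\prod_j\coth\frac{h_j}2\le\prod_j\Big(1+\frac2{h_j}\Big).
\]

\begin{lemma}\label{holo}
Let $g$ be a bounded holomorphic function on $\T_\rho$, scalar or vector-valued. Let $h<\rho$ and $0<\delta\le\min(1,h_1,\dots,h_n)$.
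\begin{enumerate}
\item[(a)] $|Dg|_{\rho-h}\le|g|_\rho/\delta$.
\item[(b)] If $\mathcal D(\omega,h)<\infty$, the equation $\partial_\omega S=g-\langle g\rangle$ has a solution with $|S|_{\rho-h}\le\mathcal D(\omega,h)|g|_\rho$.
\item[(c)] If $g$ is real on the real torus and $r\le\rho-h$, then
\[
|\Im g|_r\le\frac4\delta\,|g|_\rho\sum_j\frac{e^{r_j}-1}{e^{\rho_j}-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Cauchy's inequality on complex lines. Part (b) follows from $|\hat g_k|\le|g|_\rho e^{-\rho\cdot|k|}$. For (c), move the imaginary parts of the variables to $0$ one at a time. By the Fourier expansion in $\theta_j$, the $j$-th move changes $g$ by at most
\[
2|g|_\rho\sum_{k\ge1}e^{-k\rho_j}(e^{kr_j}-1)
=2|g|_\rho\,\frac{e^{\rho_j-r_j}}{e^{\rho_j-r_j}-1}\cdot\frac{e^{r_j}-1}{e^{\rho_j}-1}.
\]
The first fraction is at most $1+1/\delta\le2/\delta$.
\end{proof}

\subsection{Small divisors}

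The next lemma says that $\mathcal D$ is typically not much larger than $Z$. Theorem~\ref{main} depends on $Z$ appearing to the first power.

\begin{lemma}\label{proba}
For $m\ge1$,
\[
\PP\big(\mathcal D(\omega,h)>mZ(h)\big)\le\frac2m\big(1+n+\ln Z(h)+\ln m\big).
\]
\end{lemma}

\begin{proof}
Put $w_k=e^{-h\cdot|k|}$, $X_k=w_k/|k\cdot\omega|$ and $\lambda=mZ(h)\ge1$. For $k\ne0$ we have $\PP(X_k>t)\le2w_k/t$. Hence
\[
\mathbb E\min(X_k,\lambda)\le\int_0^\lambda\min(1,2w_k/t)\,dt\le2w_k(1+\ln\lambda+h\cdot|k|).
\]
Moreover $\sum_kw_k\,h\cdot|k|=Z(h)\sum_jh_j/\sinh h_j\le nZ(h)$. If $\sum X_k>\lambda$, then $\sum\min(X_k,\lambda)\ge\lambda$. Markov's inequality now gives the result.
\end{proof}

\section{Application to KAM theory}

\subsection{Statement of the KAM theorem on a sequence of strips}

All our persistence results come from one statement. Put
\[
t_i=\frac1{4(i+1)(i+2)},\qquad Z_*(h)=\prod_{i\ge0}Z(t_ih)^{2^{-i-1}},
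\]
and note that $\sum_{i\ge0}4t_i=1$.

Let $\Lambda_1\subset\Lambda_2\subset\cdots$ be finite subsets of a finite or countable set $\Lambda$. For each $\nu\ge1$, we are given vectors $\rho^\nu,h^\nu\in(0,\infty)^{\Lambda_\nu}$ with $h^\nu\le\rho^\nu/2$, and numbers $\sigma_\nu>0$ and $R_\nu\ge2^\nu$. We assume that
\begin{equation}\label{S1}
\#\Lambda_\nu\le R_\nu,\qquad h^\nu_j\ge1/R_\nu,
\end{equation}
and that, for $\nu'<\nu$ and $j\in\Lambda_{\nu'}$,
\begin{equation}\label{S2}
\rho_j^\nu\le\rho^{\nu'}_j-2h^{\nu'}_j,\qquad
\frac{e^{\rho^\nu_j}-1}{e^{\rho^{\nu'}_j-h^{\nu'}_j}-1}\le R_{\nu'}\sigma_\nu .
\end{equation}

\begin{Main}\label{engine}
There is an absolute constant $c_0>0$ with the following property. For $0<\gamma<1$ there is a set $\mathcal K$ with $\PP(\mathcal K)\ge1-\gamma$, depending only on $\gamma$ and the above data, such that the following holds. Let $0<\kappa\le1$ and $f=\sum_{\nu\ge1}f_\nu$, where $f_\nu$ is a real entire periodic function of $(\theta_j)_{j\in\Lambda_\nu}$ and
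\begin{equation}\label{small}
|f_\nu|_{\rho^\nu+\sigma_\nu}\le c_0\kappa\gamma^4R_\nu^{-13}Z_*(h^\nu)^{-2}.
\end{equation}
Then \eqref{Ham} has a KAM torus of each frequency $\omega\in\mathcal K$, with $|u|_{\ell^2}\le\kappa$ and $|p-\omega|_{\ell^1}\le\kappa$.
\end{Main}

\subsection{KAM step}

Fix a real entire periodic potential $F$ of $n$ angles, and $\omega\in\R^n$. An \emph{approximate torus} on $\T_\rho$ consists of a map $\psi=\mathrm{Id}+u$ with $u$ periodic and $D\psi$ invertible, a closed one-form $\zeta$, and a constant $E$. All of them are holomorphic on $\T_\rho$ and real on the real torus. We associate with it
\[
B=(D\psi)^{-1}(D\psi)^{-T},\qquad b=B\zeta-\omega,\qquad g=\tfrac12B\zeta\cdot\zeta+F\circ\psi-E.
\]
It is called \emph{exact} if $b=0$ and $g=0$.

Suppose it is exact and $|Du|_\rho\le1/8$. Then $\psi$ is a diffeomorphism of the real torus. The form $P=\psi_*\zeta$ is closed and satisfies $\frac12|P|^2+F=E$ and $P\circ\psi=D\psi\,\omega$. So the graph of $P$ is a KAM torus of frequency $\omega$.

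\begin{proposition}\label{step}
Let $4h<\rho$, $0<\delta\le\min(1,h_1,\dots,h_n)$ and $\lambda\ge\mathcal D(\omega,h)$. Assume that an approximate torus on $\T_\rho$ satisfies
\[
|Du|_\rho\le\tfrac18,\qquad|g|_\rho\le\epsilon,\qquad|b|_\rho\le\lambda\epsilon/\delta,\qquad\tau:=\lambda^2\epsilon/\delta^2\le\tfrac1{20}.
\]
Put $\rho^+=\rho-4h$ and $\epsilon^+=200\tau\epsilon$. Then there is an approximate torus on $\T_{\rho^+}$ with
\begin{gather*}
|g^+|_{\rho^+}\le\epsilon^+,\qquad|b^+|_{\rho^+}\le\lambda\epsilon^+/\delta,\qquad|\psi^+-\psi|_{\rho^+}\le12\tau\delta,\\
1+|Du^+|_{\rho^+}\le(1+|Du|_\rho)(1+10\tau).
\end{gather*}
\end{proposition}

\begin{proof}
Put $\beta=\lambda\epsilon/\delta$, so that $\beta^2=\tau\epsilon$ and $\lambda\beta=\tau\delta$. The bound on $Du$ gives $|B-\mathrm{Id}|_\rho\le1/2$.

\medskip\noindent\textit{1. Correction of the form.} By Lemma~\ref{holo}, we can solve $\partial_\omega S=\langle g\rangle-g$ with $|\nabla S|_{\rho-2h}\le\beta$. Set
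\[
\xi=-\langle B\rangle^{-1}\langle b+B\nabla S\rangle,\qquad w=\xi+\nabla S,\qquad z=b+Bw .
\]
Then $\langle z\rangle=0$, $|\xi|\le5\beta$, $|w|_{\rho-2h}\le6\beta$ and $|z|_{\rho-2h}\le10\beta$.

Replacing $\zeta$ by $\zeta+w$ changes $b$ into $z$. It changes $g$ into $g+(\omega+b)\cdot w+\frac12Bw\cdot w$. Since $g+\omega\cdot w$ is constant, it can be absorbed into $E$. The new error is then
\[
\tilde g=b\cdot w+\tfrac12Bw\cdot w,\qquad|\tilde g|_{\rho-2h}\le33\beta^2\le\epsilon^+ .
\]

\noindent\textit{2. Change of angles.} Solve $\partial_\omega v=z$. Lemma~\ref{holo} gives $|v|_{\rho-3h}\le10\tau\delta\le\delta/2$ and $|Dv|_{\rho^+}\le10\tau\le1/2$. Let $\chi=\mathrm{Id}+v$. For $\theta\in\T_{\rho^+}$, the segment from $\theta$ to $\chi(\theta)$ lies in $\T_{\rho-3h}$.

Define $\psi^+=\psi\circ\chi$ and $\zeta^+=\chi^*(\zeta+w)$. Then $g^+=\tilde g\circ\chi$ and $\omega+b^+=(D\chi)^{-1}(\omega+z\circ\chi)$. As $D\chi\,\omega=\omega+z$, we get
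\[
b^+=(D\chi)^{-1}(z\circ\chi-z),\qquad|b^+|_{\rho^+}\le2\cdot\frac{10\beta}\delta\cdot10\tau\delta=\frac{\lambda\epsilon^+}\delta .
\]
The last two estimates follow from $|D\psi|_\rho\le9/8$ and $D\psi^+=(D\psi\circ\chi)D\chi$.
\end{proof}

\subsection{Iterations and convergence}

\begin{proof}[Proof of Theorem~\ref{engine}]
We add the terms $f_\nu$ one at a time, and after each addition we iterate the KAM step to convergence.

\medskip\noindent\textit{1. The frequencies.} Put
\[
m_{\nu,i}=\Big(\frac{12R_\nu^2}{\gamma t_i}\Big)^2,\qquad\lambda_{\nu,i}=m_{\nu,i}Z(t_ih^\nu).
\]
Let $\mathcal K$ be the set of $\omega$ whose restriction to $\Lambda_\nu$ satisfies $\mathcal D(\omega,t_ih^\nu)\le\lambda_{\nu,i}$ for all $\nu$ and $i$. By \eqref{S1}, both $1+\#\Lambda_\nu$ and $\ln Z(t_ih^\nu)$ are at most $2R_\nu^2/t_i$. Using $\ln m\le2\sqrt m$, Lemma~\ref{proba} shows that the condition of index $(\nu,i)$ fails with probability at most $\gamma t_i/R_\nu^2$. Hence $\PP(\mathcal K)\ge1-\gamma$. We fix $\omega\in\mathcal K$.

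The numbers $K_{\nu,i}=200(\lambda_{\nu,i}R_\nu/t_i)^2$ increase with $i$, and
\[
K_\nu:=\prod_{i\ge0}K_{\nu,i}^{2^{-i-1}}=C_0R_\nu^{10}\gamma^{-4}Z_*(h^\nu)^2
\]
for an absolute constant $C_0$. We take $c_0=1/(4C_0)$. The right-hand side of \eqref{small} is then $x_\nu/K_\nu$, where $x_\nu=\kappa R_\nu^{-3}/4$.

\medskip\noindent\textit{2. The induction.} We construct exact tori $\psi_\nu=\mathrm{Id}+u_\nu$ for $F_\nu=f_1+\dots+f_\nu$, on the strips of width $\rho^\nu-h^\nu$, such that on these strips
\begin{equation}\label{ind}
|\psi_\nu-\psi_{\nu-1}|\le\frac{x_\nu}{R_\nu},\qquad1+|Du_\nu|\le\exp\Big(\frac{x_1+\dots+x_\nu}{10}\Big).
\end{equation}
The last quantity is smaller than $9/8$. We start from $\psi_0=\mathrm{Id}$ and $\zeta=\omega$. An exact torus extends to new angles by the identity, with $\zeta_j=\omega_j$ in the new directions.

Assume the construction done up to $\nu-1$. By \eqref{S2}, $\psi_{\nu-1}$ is defined on $\T_{\rho^\nu}$. Apply Lemma~\ref{holo}(c) to each difference $\psi_{\nu'}-\psi_{\nu'-1}$, with $\delta=1/R_{\nu'}$. By \eqref{S1}, \eqref{S2} and \eqref{ind},
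\[
|\Im u_{\nu-1}|_{\rho^\nu}\le\sum_{\nu'<\nu}4R_{\nu'}^2x_{\nu'}\sigma_\nu<\sigma_\nu .
\]
So $\psi_{\nu-1}$ maps $\T_{\rho^\nu}$ into $\T_{\rho^\nu+\sigma_\nu}$. For the potential $F_\nu$, the previous torus therefore has errors $b=0$ and $g=f_\nu\circ\psi_{\nu-1}$, with $|g|_{\rho^\nu}\le\epsilon_0:=x_\nu/K_\nu$.

Apply Proposition~\ref{step} repeatedly. At step $i$ use $h=t_ih^\nu$, $\delta=t_i/R_\nu$ and $\lambda=\lambda_{\nu,i}$. The errors obey $\epsilon_{i+1}=K_{\nu,i}\epsilon_i^2$, and the hypothesis on $b$ is reproduced because $\lambda/\delta$ increases with $i$. Since $K_{\nu,i}$ increases with $i$,
\[
200\tau_i=K_{\nu,i}\epsilon_i=\epsilon_0^{2^i}K_{\nu,i}\prod_{l<i}K_{\nu,l}^{2^{i-1-l}}\le(\epsilon_0K_\nu)^{2^i}=x_\nu^{2^i}.
\]
Thus $\sum\tau_i\le x_\nu/100$, and all the hypotheses of the proposition hold at every step.

The total loss of width is $h^\nu$. The maps $\psi$ converge uniformly on $\T_{\rho^\nu-h^\nu}$, and $b$ and $g$ tend to $0$. The closed forms $\zeta=B^{-1}(\omega+b)$ then converge locally uniformly. The limit is an exact torus satisfying \eqref{ind}.

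\medskip\noindent\textit{3. The limit.} From now on the angles are real. By \eqref{ind} and Cauchy's inequality, $|D(u_\nu-u_{\nu-1})|\le x_\nu$. As at most $R_\nu$ angles are involved and $|\omega_j|\le1$,
\[
|\partial_\omega(u_\nu-u_{\nu-1})|_{\ell^1}\le R_\nu x_\nu .
\]
So $u_\nu\to u$ uniformly in $\ell^2$, and $\partial_\omega u_\nu\to\partial_\omega u$ uniformly in $\ell^1$. Both limits are continuous and bounded by $\kappa$.

The maps $u_\nu$ and $u$ are $\frac18$-Lipschitz with respect to displacements in $\ell^2$. By the contraction principle, $\psi=\mathrm{Id}+u$ is a continuous bijection of the compact space $\T^\Lambda$, hence a homeomorphism. Also $|\psi_\nu^{-1}-\psi^{-1}|_{\ell^2}\le\frac87\sup|u_\nu-u|_{\ell^2}$.

The $\nu$-th torus is the graph of
\[
c_\nu+\nabla S_\nu=\omega+(\partial_\omega u_\nu)\circ\psi_\nu^{-1},\qquad S_\nu(0)=0.
\]
The last term converges uniformly in $\ell^1$. Taking means, we see that $c_\nu-\omega$ and $\nabla S_\nu$ converge in $\ell^1$, the latter uniformly. Hence $S_\nu$ converges uniformly.

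By \eqref{small} and Cauchy's inequality, $F_\nu\to f$ and $\partial_jF_\nu\to\partial_jf$ uniformly. So \eqref{HJ} passes to the limit, and so do the equations of motion satisfied by $t\mapsto\psi_\nu(\varphi+t\omega)$.
\end{proof}

\subsection{Proof of Theorem~\ref{KAM}}\label{sec:B}

Let $y_\nu=2^\nu$, $\Lambda_\nu=\{j:a_jy_\nu>1\}$ and $n_\nu=\#\Lambda_\nu$. For $\nu\ge1$ choose
\[
\rho^\nu_j=\frac1{a_jy_\nu},\qquad h^\nu=\frac{\rho^\nu}4,\qquad\sigma_\nu=\frac1{y_\nu},\qquad R_\nu=4n_\nu y_\nu .
\]
Condition \eqref{S1} and the first part of \eqref{S2} are clear. Since $(e^x-1)/x$ is increasing, the quotient in \eqref{S2} is at most $\frac43y_{\nu'}/y_\nu$, which gives the second part. For $t\le1$,
\[
Z(th^\nu)\le\prod_{j\in\Lambda_\nu}(1+8a_jy_\nu/t)\le(9/t)^{n_\nu}W(y_\nu).
\]
Hence $Z_*(h^\nu)\le C^{n_\nu}W(y_\nu)$.

Let $\Pi_\nu$ apply $J_{a_jy_\nu}$ in each variable $\theta_j$. It averages over the angles outside $\Lambda_\nu$, and $\Pi_0f=\langle f\rangle$. Put $f_\nu=\Pi_\nu f-\Pi_{\nu-1}f$.

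Change the $n_\nu$ non-trivial factors of $\Pi_\nu$ into those of $\Pi_{\nu-1}$ one at a time. This writes $f_\nu$ as a sum of $n_\nu$ terms. Each contains one difference $J_{a_jy_\nu}-J_{a_jy_{\nu-1}}$, and its other factors have norm at most $C$. We have $|\partial_j^lf|\le|f|_sM_l(a_j/s)^l$. So Lemma~\ref{smooth}, optimized in $l$, gives
\[
\|f_\nu\|_\infty\le C^{n_\nu}|f|_s\,e^{-\Omega(sy_\nu/C)}.
\]
The function $f_\nu$ is a trigonometric polynomial of degree less than $a_jy_\nu$ in $\theta_j$. By Bernstein's inequality in each variable, $|f_\nu|_{\rho^\nu+\sigma_\nu}\le e^{2n_\nu}\|f_\nu\|_\infty$.

Finally, $R_\nu^{13}\le C^{n_\nu}y_\nu^{13}$ and $C^{n_\nu}W(y_\nu)\le W(Cy_\nu)$. Thus the hypothesis of Theorem~\ref{KAM}, with a large enough constant, implies \eqref{small}. The series $\sum f_\nu$ converges uniformly and has the Fourier coefficients of $f-\langle f\rangle$, so it equals this function. Theorem~\ref{engine} applies.\qed

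\subsection{Persistence in Theorem~\ref{lattice}}

In this subsection, constants depend on $d$. For $\nu\ge1$, put $L_\nu=2^\nu$, $y_\nu=e^{L_\nu}$ and $\sigma_\nu=1/y_\nu$. For $j\in\Z^d$, put
\[
w^\nu_j=\exp\Big(\Big(\frac14+\frac1{4L_\nu}\Big)|j|-L_\nu\Big),\qquad\rho^\nu_j=\ln(1+w^\nu_j),\qquad h^\nu=\frac{\rho^\nu-\rho^{\nu+1}}2 .
\]
Let $\Lambda_\nu=\{j\in\Lambda:|j|\le r_\nu\}$, where $r_\nu=A_0L_\nu^{d+1}$ and $A_0$ is chosen below.

\medskip\noindent\textit{1. The strips.} Write $L=L_\nu$. We have $w^{\nu+1}_j=w^\nu_je^{-x}$ with $x=L+|j|/(8L)$, and
\[
2h^\nu_j=\ln\frac{1+w^\nu_j}{1+w_j^\nu e^{-x}}.
\]
This expression increases with $w_j^\nu$, and $w_j^\nu\ge e^{-L}$. So $h_j^\nu\ge e^{-L}/8$ for all $j$. If $|j|\ge8L$, then $w_j^{\nu+1}\ge1$, and so $2h^\nu_j\ge x-\ln2\ge|j|/(8L)$. Therefore, for $t\le1$,
\[
\ln Z(th^\nu)\le(16L+1)^d\ln\Big(1+\frac{16e^L}t\Big)+\sum_{j\ne0}\ln\coth\frac{t|j|}{32L}\le Ct^{-d}L^{d+1}.
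\]
The quotient in \eqref{S2} is at most $w_j^\nu/w_j^{\nu'+1}\le y_{\nu'}^2\sigma_\nu$. So \eqref{S1} and \eqref{S2} hold with $R_\nu=C(A_0)y_\nu^2$. We obtain
\[
R_\nu^{13}Z_*(h^\nu)^2\le C'(A_0)\exp(C_1L_\nu^{d+1}),
\]
where $C_1$ depends only on $d$.

\medskip\noindent\textit{2. The potential.} Let $X_\nu$ be the sum \eqref{coll} restricted to $\Lambda_\nu$, and let $V_\nu=J_{y_\nu}V$. Put $f_1=V_1(X_1)$ and, for $\nu\ge2$,
\[
f_\nu=V_\nu(X_\nu)-V_{\nu-1}(X_{\nu-1}).
\]
Then $\sum f_\nu=V(X)$. We have $e^{\rho_j^\nu+\sigma_\nu}-1\le5e^{|j|/2}/y_\nu$. On the strip of width $\rho^\nu+\sigma_\nu$, it follows that
\[
|\Im X_\nu|+|\Im X_{\nu-1}|\le C/y_\nu,\qquad|X_\nu-X_{\nu-1}|\le Ce^{-r_{\nu-1}/3}.
\]
On this strip, Lemma~\ref{smooth} gives $|f_1|\le C|V|_s$ and, for $\nu\ge2$,
\[
|f_\nu|\le C|V|_s\big(e^{-\Omega(sy_{\nu-1}/C)}+y_\nu e^{-r_{\nu-1}/3}\big).
\]
Take $A_0=3\cdot2^{d+1}(C_1+1)$ and $C_d=2^{d+1}C_1$. If $\ell>C_d$, the bracket is $O(\exp(-C_1L_\nu^{d+1}))$. So \eqref{small} holds when $|V|_s$ is below a threshold independent of $\Lambda$.\qed

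\subsection{Persistence in Theorem~\ref{fourier}}

Let $y_\nu=2^\nu$ and $k_\nu=y_\nu^{1+1/\eta}$. Let $f_1$ collect the modes with $|k|_\eta\le k_1$. For $\nu\ge2$, let $f_\nu$ collect those with $k_{\nu-1}<|k|_\eta\le k_\nu$. Take
\[
\Lambda_\nu=\{j:j^\eta\le k_\nu\},\quad\rho_j^\nu=\frac{j^\eta}{y_\nu},\quad h^\nu=\frac{\rho^\nu}4,\quad\sigma_\nu=\frac1{y_\nu},\quad R_\nu=4y_\nu\#\Lambda_\nu .
\]
Conditions \eqref{S1} and \eqref{S2} are checked as in \S\ref{sec:B}. Comparison with an integral gives $\ln Z(th^\nu)\le C_\eta(y_\nu/t)^{1/\eta}$. Hence $R_\nu^{13}Z_*(h^\nu)^2\le\exp(C'_\eta y_\nu^{1/\eta})$.

On the other hand, $|f_1|_{\rho^1+\sigma_1}\le C_\eta\|f\|_{\eta,s}$ and, for $\nu\ge2$,
\[
|f_\nu|_{\rho^\nu+\sigma_\nu}\le\|f\|_{\eta,s}\exp\big((2-2^{-1/\eta}s)\,y_\nu^{1/\eta}\big).
\]
If $s\ge2^{1/\eta}(C_\eta'+2)$ and $\|f\|_{\eta,s}$ is small, then \eqref{small} holds.\qed

\section{Destruction of invariant tori}

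Let $m_1,\dots,m_n$ be positive integers, with $n\ge2$. In this section we write
\[
\bar m=\max_jm_j,\qquad\mathcal N=\prod_{j\le n}(m_j+1).
\]

\subsection{Destruction of one frequency}

\begin{proposition}\label{propone}
For every $\omega\in[0,1]^\Lambda$ there is a trigonometric polynomial $f(\theta_1,\dots,\theta_n)$, of degree at most $2m_j$ in $\theta_j$, with
\[
\sum_k|\hat f_k|\le Cn^7\bar m^{14}\mathcal N^{-2},
\]
for which \eqref{Ham} has no invariant torus of frequency $\omega$.
\end{proposition}

\begin{proof}
\textit{1. Two resonances.} Put $\alpha=4n\bar m^2/\mathcal N$. We claim that there are linearly independent $k,k'\in\Z^n$ with
\[
|k_j|,|k_j'|\le m_j,\qquad|k\cdot\omega|,|k'\cdot\omega|\le\alpha .
\]
If $\mathcal N<4\bar m$, then $\alpha\geq 1$ and two basis vectors will do. Otherwise, cut $[0,n\bar m]$ into $\lceil\mathcal N/(2\bar m)\rceil-1\ge\mathcal N/(4\bar m)$ equal intervals. One of them contains $k\cdot\omega$ for more than $2\bar m$ points $k$ of the box $\prod\{0,\dots,m_j\}$. A line contains at most $\bar m+1$ points of this box. So two differences of these points are independent, which proves the claim.

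Let $L=\sqrt n\,\bar m$, so that $|k|,|k'|\le L$. Define
\[
f=-\delta G,\qquad G(\theta)=\sin^2\frac{k\cdot\theta}2\,\sin^2\frac{k'\cdot\theta}2,\qquad\sqrt\delta=600L^5\alpha .
\]
The sum of the moduli of the Fourier coefficients of $f$ is at most $\delta$, as required.

Let $\Pi$ be the plane spanned by $k$ and $k'$, and let $(v,v')$ be the dual basis of $\Pi$. Since $|k\wedge k'|\ge1$, we have $|v|,|v'|\le L$. The orthogonal projection of $\omega$ on $\Pi$ therefore satisfies
\[
|\omega_\Pi|\le2L\alpha=\sqrt\delta/(300L^4).
\]

\noindent\textit{2. The torus is close to the critical energy.} Assume that there is an invariant torus of frequency $\omega$. The components of $p$ orthogonal to $\Pi$ are conserved. On the torus they must therefore equal those of $\omega$. In particular, for $j>n$ the derivative $\partial_jS$ is constant, hence zero. So $S$ depends only on the first $n$ angles.

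The $\Pi$-component of the momentum on the torus is then $Q=\langle Q\rangle+\nabla S$. By \eqref{HJ},
\[
|Q|^2=q^2+2\delta G,\qquad q:=\min|Q| .
\]
Along a solution on the torus, $|Q|^2=Q\cdot\dot\theta=\langle Q\rangle\cdot\dot\theta+\frac d{dt}S$. The time average of this quantity is $\langle Q\rangle\cdot\omega_\Pi$. Hence
\[
q^2\le(q+\sqrt{2\delta})\,|\omega_\Pi| .
\]
This first gives $q\le\sqrt\delta/2$. It then gives $q^2\le\delta/(150L^4)$, so that $q\le\sqrt\delta/(12L^2)$.

\medskip\noindent\textit{3. The eikonal equation in a cell.} Let $U$ be the restriction to $\Pi$ of a primitive of $Q$ on $\R^n$. It is of class $C^1$, and $\nabla U=Q$ because $Q$ takes its values in $\Pi$. Consider the parallelogram
\[
\mathcal C=\{xv+x'v':0\le x,x'\le2\pi\}.
\]
In its interior $G>0$, so $U$ has no critical point there. Thus $U$ attains its extrema over $\mathcal C$ on the boundary. On the boundary $G=0$ and $|\nabla U|=q$, and the perimeter is at most $8\pi L$. Hence
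\[
\operatorname{osc}_{\mathcal C}U\le4\pi Lq\le\frac{\pi\sqrt\delta}{3L}.
\]
Now consider the disc of radius $r=\pi/(2L)$ around the center $\theta_0$ of $\mathcal C$. It lies in $\mathcal C$, and on it $G\ge1/4$, so $|\nabla U|\ge\sqrt{\delta/2}$. For $0<\lambda<\sqrt{\delta/2}$, the function $U-\lambda|\theta-\theta_0|$ has no interior maximum on this disc. It follows that
\[
\operatorname{osc}_{\mathcal C}U\ge r\sqrt{\delta/2}=\frac{\pi\sqrt\delta}{2\sqrt2\,L}.
\]
Since $2\sqrt2<3$, this is a contradiction.
\end{proof}

\subsection{Destruction of all tori}

Consider an operator $\mathcal L=\sum q_j\partial_j^2$, where the sum is finite and $q_j>0$. Put $q=\sum q_j$.

\begin{lemma}\label{second}
Let $\theta(t)$ be a solution on an invariant torus, and let $\lambda_+,\lambda_-,\tau>0$. Assume that $\mathcal Lf\ge-\lambda_-$ everywhere, and that $\mathcal Lf(\theta(t))\ge\lambda_+$ for $|t|\le\tau$. If $\lambda_+\ge8\lambda_-$, then
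\[
\lambda_+^2\tau^2\le32q\lambda_- .
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be a Lipschitz curve which differs from $\theta$ in one coordinate only, and only on a bounded interval. The chain rule applies to $S\circ\Gamma$, because $\nabla S$ is continuous into $\ell^1$ and $\dot\Gamma$ is bounded. By \eqref{HJ},
\[
\frac d{dt}S(\Gamma)=\nabla S\cdot(\dot\Gamma-c)+c\cdot\nabla S\le\tfrac12|\dot\Gamma-c|^2-f(\Gamma)+E,
\]
with equality when $\Gamma=\theta$. So $\theta$ minimizes the integral of the right-hand side, and the second variation is non-negative.

With $\chi(t)=\max(0,1-|t|/T)$, this gives $\int\dot\chi^2\ge\int\chi^2\,\partial_j^2f(\theta(t))$ for each $j$. Multiply by $q_j$ and sum. For $T\ge2\tau$ we get
\[
\frac{2q}T\ge\frac{\lambda_+\tau}2-\lambda_-T .
\]
It remains to take $T=\lambda_+\tau/(4\lambda_-)$.
\end{proof}

\begin{proposition}\label{propall}
If $\mathcal N>16$, there is a trigonometric polynomial $f(\theta_1,\dots,\theta_n)$, of degree at most $m_j$ in $\theta_j$, with
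\[
\sum_k|\hat f_k|\le Cn^2\bar m^2/\mathcal N,
\]
for which \eqref{Ham} has no invariant torus in $\{\sup_j|p_j|\le2\}$.
\end{proposition}

\begin{proof}
Consider the product of normalized Fej\'er kernels
\[
G(\theta)=\prod_{j\le n}\Big|\frac1{m_j+1}\sum_{k=0}^{m_j}e^{ik\theta_j}\Big|^2 .
\]
It is non-negative and has mean $1/\mathcal N$. Its Fourier coefficients are non-negative, even in each $k_j$, and have sum $1$. In particular $G(\theta)\ge1-\frac12\sum m_j^2\theta_j^2$.

Let $f$ be the solution with zero mean of
\[
\sum_{j\le n}\partial_j^2f=\delta\,(G-1/\mathcal N),\qquad\delta=1200\,n^2\bar m^2/\mathcal N .
\]
Then $\sum|\hat f_k|\le\delta$.

Suppose there is an invariant torus in $\{\sup_j|p_j|\le2\}$, and take a solution on it with $\theta(0)=0$. Then $|\theta_j(t)|\le2|t|$, so $G(\theta(t))\ge3/4$ for $|t|\le\tau:=1/(3\sqrt n\,\bar m)$. Lemma~\ref{second} applies with $q=n$, $\lambda_+=\delta/2$ and $\lambda_-=\delta/\mathcal N$. It gives $\delta\le1152\,n^2\bar m^2/\mathcal N$, a contradiction.
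\end{proof}

\subsection{Proofs of Theorems~\ref{one}, \ref{all} and~\ref{fourier}}

For Theorems~\ref{one} and~\ref{all}, let $n=\#\{j:2a_jy\ge1\}$ and $m_j=\lfloor2a_jy\rfloor$. In Theorem~\ref{one} we have $n\ge2$. Proposition~\ref{propall} and its proof also hold for $n=1$. We have $\bar m\le2y$ and
\[
\mathcal N\ge\prod_{j\le n}\max(2,2a_jy)=2^nW(y).
\]
The factor $2^n$ absorbs the powers of $n$. If $|k_j|\le a_jy'$ for all $j$, then $|e^{ik\cdot\theta}|_s\le e^{\Omega(sy')}$. The two theorems now follow from Propositions~\ref{propone} and~\ref{propall}, with $y'=4y$ and $y'=2y$ respectively.

For the second half of Theorem~\ref{fourier}, apply Proposition~\ref{propall} with $m_1=\dots=m_n=1$. The modes involved satisfy $|k|_\eta\le n^{1+\eta}$. So $\|f\|_{\eta,s}\le Cn^22^{-n}e^{sn}$, which tends to zero if $s<\ln2$.\qed

\subsection{Destruction in Theorem~\ref{lattice}}

Let $L$ be a large integer, and assume that $\Lambda$ contains the cube $\{|j|\le L\}$. This cube has $n=(2L+1)^d$ points. Put
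\[
l=\lfloor n/16\rfloor-1,\qquad m=e^{2L},\qquad\delta=e^{-lL},
\]
and define
\[
V(x)=-\delta\,(1+z^2)^{-l},\qquad z=1+mx .
\]

\noindent\textit{1. There is no torus.} Take $\mathcal L=\sum_{|j|\le L}e^{|j|}\partial_j^2$, so that $q\le ne^L$. We have
\[
\mathcal LX=\sum_{|j|\le L}\cos\theta_j\ge\max(-n,\,n-e^LX),\qquad\sum_{|j|\le L}e^{|j|}(\partial_jX)^2\le2X .
\]
For $x\ge0$,
\[
V'(x)=2l\delta mz(1+z^2)^{-l-1}>0,\qquad xV''(x)\ge-2(l+1)V'(x).
\]
Since $4(l+1)\le n/4$, it follows that $\mathcal Lf\ge V'(X)(\mathcal LX-n/4)$.

Where $X\le e^{-L}$, this gives $\mathcal Lf\ge nV'(X)/2>0$. Where $X\ge e^{-L}$, we have $z\ge e^L$ and $\mathcal Lf\ge-2nV'(X)$. Therefore
\begin{align*}
\mathcal Lf&\ge-\lambda_-:=-4nl\delta m\,e^{-2lL}&&\text{everywhere},\\
\mathcal Lf&\ge\lambda_+:=nl\delta m\,5^{-l-1}&&\text{where }X\le1/m .
\end{align*}
Along a solution with $\theta(0)=0$ and $|p_j|\le2$, we have $X\le2\Sigma t^2$, where $\Sigma=\sum_{\Z^d}e^{-|j|}$. So we may take $\tau^2=1/(2\Sigma m)$.

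For large $L$ we have $\lambda_+\ge8\lambda_-$. If this solution lay on an invariant torus, Lemma~\ref{second} would give
\[
e^{-lL}5^{-l-1}\le\lambda_+\le\frac{32q}{\tau^2}\cdot\frac{\lambda_-}{\lambda_+}\le256\,\Sigma\,n\,e^{3L}\,5^{l+1}e^{-2lL}.
\]
This is false for large $L$, since $l\ge L^d/10$.

\medskip\noindent\textit{2. The potential is small.} Take $c_d=4^{-d-1}/20$. If $\ell<c_d$, there are arbitrarily large integers $L$ such that, with $y=e^{3L}$,
\[
\Omega(y)\le L^{d+1}/20\le lL/2 .
\]
On the strip $|\Im x|\le1/(2m)$ we have $|1+z^2|\ge3/4$. Cauchy's inequality then gives
\[
|V|_s\le2^l\delta\,\sup_{r\in\N}\frac{r!\,(2ms)^r}{M_r}.
\]
Let $r_0=\lceil lL/2\rceil$. For large $L$ we have $2e\,ms\,r_0\le y$.

If $r\le r_0$, the quotient is at most $y^r/M_r\le e^{\Omega(y)}$. Next, $M_{r_0}\ge y^{r_0}e^{-\Omega(y)}\ge(y/e)^{r_0}$, so that
\[
(M_{r_0}/r_0!)^{1/r_0}\ge y/(er_0)\ge2ms .
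\]
By \eqref{H1}, the sequence $(M_r/r!)^{1/r}$ is non-decreasing. So the quotient is at most $1$ for $r\ge r_0$. We conclude that $|V|_s\le2^le^{-lL/2}$, which tends to zero.\qed

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{finite}}

Write $\pi_n=a_1\cdots a_n$. We have $W(y)=\max_n\pi_ny^n$, and $t^le^{-\Omega(t)}\le M_l$ for all $t$ and $l$. Hence
\begin{equation}\label{up}
y^{13}W(Cy)^2e^{-\Omega(sy/C)}\le\sup_n\pi_n^2\,C^{2n}(C/s)^{2n+13}M_{2n+13}.
\end{equation}
By \eqref{H2}, $M_{2n+13}\le B^{13(2n+13)}M_{2n}$. So the right-hand side of \eqref{up} is finite when $s>C^2B^{13}s_*$. Theorem~\ref{KAM} then gives (i).

By \eqref{H1}, the sequence $M$ is log-convex and $\mu_l\to\infty$. In particular $e^{\Omega(\mu_l)}=\mu_l^l/M_l$. For large $n$, apply Theorem~\ref{one} with $l=2n-14$ and $y=\mu_l/(4s)$. Since $W(y)\ge\pi_ny^n$, the potential obtained satisfies
\begin{equation}\label{down}
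|f|_s\le\frac{C(4s)^{2n-14}}{M_{2n-14}\,\pi_n^2}\le\frac{C(4s)^{2n-14}B^{28n}}{M_{2n}\,\pi_n^2}.
\end{equation}
If $s_*>4B^{14}s$, this tends to zero along a subsequence, which proves (ii).

Similarly, Theorem~\ref{all} with $l=n-2$ and $y=\mu_l/(2s)$ gives
\[
|f|_s\le\frac{C(2s)^{n-2}B^{2n}}{M_n\,\pi_n}.
\]
Under \eqref{MG}, there is a constant $B_1$ with $M_n\ge B_1^{-n}M_{2n}^{1/2}$. So this bound tends to zero along a subsequence when $s_*>2B^2B_1s$, which proves (iii).

In the setting of Corollary~\ref{finite}, $W(y)=y^N$ for $y\ge1$. Inequality \eqref{up} then holds with the single term $n=N$, and Theorem~\ref{KAM} with $\gamma=1/2$ gives $\varepsilon_N\ge e^{-O(N)}/M_{2N}$. Inequality \eqref{down} with $n=N$ applies to every frequency, and gives $\varepsilon_N\le e^{O(N)}/M_{2N}$.\qed

\end{document}
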